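\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\PW}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Extreme eigenvalues of random Toeplitz and Hankel matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_n$ be the symmetric $n\times n$ Toeplitz matrix generated by independent
standardized random variables. Sen and Vir\'ag found the first-order asymptotics
of its largest eigenvalue and conjectured that the fluctuations are Gumbel. We
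prove this conjecture, with explicit normalizing constants, under a moment
condition slightly stronger than finite variance. The top of the spectrum
converges to a Poisson process in which every point is doubled. We also find the
shape of the top eigenvectors and the limit law of the extreme eigenvalues of
random Hankel matrices.
\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{sec:intro}
Let $\{\xi_m,m\ge0\}$ be independent real random variables with mean $0$ and
variance $1$, and assume that
\begin{equation}\label{eq:moment}
\text{the family }\{\xi_m^2\log^2(e+|\xi_m|),\,m\ge0\}\text{ is uniformly integrable.}
\end{equation}
Consider the Toeplitz and Hankel matrices
$$
T_n=(\xi_{|j-k|})_{j,k=1}^n,\qquad H_n=(\xi_{j+k})_{j,k=1}^n.
$$
Eigenvalues are listed in decreasing order, $\lambda_1\ge\lambda_2\ge\dots$.
Meckes~\cite{Meckes} and Adamczak~\cite{Adamczak} showed that $\|T_n\|$ is of
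order $\sqrt{n\log n}$. Sen and Vir\'ag~\cite{SV} identified the constant: if
$\sup_m\E|\xi_m|^{2+\varepsilon}<\infty$ for some $\varepsilon>0$, a condition
which implies~\eqref{eq:moment}, then
\begin{equation}\label{eq:SV}
\frac{\lambda_1(T_n)}{\sqrt{2n\log n}}\to\sqrt K=0.8288\ldots\quad\text{in probability.}
\end{equation}
Here, with $I=[-\frac12,\frac12]$ and functions on $I$ extended by zero,
\begin{equation}\label{eq:K}
K=\sup\{\|v*v\|_2^2:\ v\in L^2(I;\C),\ \|v\|_2=1\}.
\end{equation}
They conjectured that the top of the spectrum of $T_n$ is asymptotically Poisson,
so that $\lambda_1(T_n)$ has Gumbel fluctuations. They also conjectured that the
top eigenvector is localized near one frequency, with a profile given by the
maximizer in~\eqref{eq:K}.

The purpose of this paper is to determine the fluctuations and the profile, and
to obtain the fluctuations for $H_n$ as well. We will see in
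Proposition~\ref{prop:var} that~\eqref{eq:K} has exactly one positive maximizer
$f$. Let $\mu_0\ge\mu_1\ge\dots$ be the eigenvalues of the integral operator on
$L^2(I)$ with kernel $(f*f)(x-y)$. They satisfy $\mu_0=K$, $\mu_1=K/3$ and
$\sum_{k\ge2}\mu_k<K/3$. Put $w=(\int_Ix^2f^2(x)dx)^{1/2}$, and let
$\Gamma_1>\Gamma_2>\dots$ be the points of a Poisson process on $\R$ with
intensity $e^{-\tau}d\tau$.

We begin with Toeplitz matrices. Define
$$
\theta_T=\frac w{\sqrt3}\prod_{k\ge2}\sqrt{\frac{K-\mu_k}{K-3\mu_k}}
$$
and
\begin{equation}\label{eq:abT}
a_n=\sqrt{Kn}\left(\sqrt{2\log n}+\frac{\log\theta_T}{\sqrt{2\log n}}\right),
\qquad b_n=\sqrt{\frac{Kn}{2\log n}}.
\end{equation}

\begin{theorem}\label{th:T}
In the sense of finite-dimensional distributions,
$$
\left(\frac{\lambda_k(T_n)-a_n}{b_n}\right)_{k\ge1}\to
(\Gamma_1,\Gamma_1,\Gamma_2,\Gamma_2,\dots).
$$
Jointly with this, the same sequence formed from $-T_n$ converges to an
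independent copy of the limit. In particular, for every $\tau\in\R$,
$$
\P[\lambda_1(T_n)\le a_n+b_n\tau]\to e^{-e^{-\tau}},\qquad
\P[\|T_n\|\le a_n+b_n\tau]\to e^{-2e^{-\tau}}.
$$
\end{theorem}

\begin{remark}
Thus the Gumbel conjecture is true, and the Poisson conjecture is true once each
point is counted twice. The doubling appears because a frequency carries both a
cosine and a sine wave.
\end{remark}

\begin{theorem}\label{th:vec}
Let $v_1,v_2$ be real orthonormal eigenvectors of $T_n$ belonging to
$\lambda_1,\lambda_2$. There are random $\vartheta\in(0,\pi)$ and
$\phi_1,\phi_2\in\R$, depending on $n$, such that for $i=1,2$,
$$
\sum_{j=1}^n\left(v_i(j)-\sqrt{\tfrac2n}\,f\!\left(\tfrac jn-\tfrac12\right)
\cos(\vartheta j+\phi_i)\right)^2\to0\quad\text{in probability.}
$$
\end{theorem}

For Hankel matrices the centering contains an iterated logarithm. Define
$$
\theta_H=2w\sqrt{\frac{2\pi}3}\prod_{k\ge2}\sqrt{\frac{K+\mu_k}{K-3\mu_k}}
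$$
and
\begin{equation}\label{eq:abH}
a_n=\sqrt{\frac{Kn}2}\left(\sqrt{2\log n}+
\frac{\frac12\log\log n+\log\theta_H}{\sqrt{2\log n}}\right),
\qquad b_n=\sqrt{\frac{Kn}{4\log n}}.
\end{equation}

\begin{theorem}\label{th:H}
In the sense of finite-dimensional distributions,
$$
\left(\frac{\lambda_k(H_n)-a_n}{b_n}\right)_{k\ge1}\to(\Gamma_1,\Gamma_2,\dots).
$$
Moreover, $(\lambda_k(H_n)-\lambda_k(-H_n))/b_n\to0$ in probability for every
$k$. In particular, $\P[\|H_n\|\le a_n+b_n\tau]\to e^{-e^{-\tau}}$ for every
$\tau\in\R$.
\end{theorem}

\begin{remark}
In the terminology of~\cite[Section~2]{Kab}, the extreme-value rate of
$\lambda_1(T_n)/\sqrt{Kn}$ is $2\sqrt\pi\,\theta_Tn\sqrt{\log n}$, and that of
$\lambda_1(H_n)/\sqrt{Kn/2}$ is $2\sqrt\pi\,\theta_Hn\log n$. We do not claim
that~\eqref{eq:moment} is optimal, and we prove nothing about the bulk of the
spectrum.
\end{remark}

Our approach comes from Kabluchko's study~\cite{Kab} of the standardized Gaussian
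noise over cubes and rectangles. There, the statistic is a supremum of white
noise over a family of windows. Its high excursion intensity is computed from the
local structure of the field, following Pickands~\cite{Pickands}, and a Poisson
limit theorem for events of finite range gives the Gumbel law. In Fourier
variables, $\lambda_1(T_n)$ is also a supremum of white noise, the windows being
squares of band-limited functions. Two obstacles have to be removed. First, the
family of windows is infinite-dimensional. We locate the windows of maximal
variance and show that they are non-degenerate; the remaining directions produce
the infinite products above. Second, the windows decay slowly, so the field is
not of finite range. We deal with this by squeezing the matrix between two
tapered matrices.

The Fourier description of $T_n$ and the role of the sine kernel are due to
\cite{SV}, and the extremal problem~\eqref{eq:K} goes back to Garsia, Rodemich
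and Rumsey~\cite{GRR}. Onatski and Kargin~\cite{OK} extended~\eqref{eq:SV} to
non-symmetric and rectangular Toeplitz matrices. Gumbel limits are known for the
periodogram and for circulant matrices, whose eigenvalues are explicit;
see~\cite{DM,BS}. As far as we know, no limit law has been proved for
$\lambda_1(T_n)$ or $\lambda_1(H_n)$, even with Gaussian entries. Computing an
excursion probability as a mean sojourn volume divided by a clump volume is an
idea of Berman~\cite{Berman} and Aldous~\cite{Aldous}. The reduction of extreme
eigenvalues to independent local ones is familiar from random Schr\"odinger
operators; see~\cite{BK}. The passage to non-Gaussian entries uses Lindeberg's
method with a soft maximum, as in~\cite{Chatterjee}.

\section{The extremal window}\label{sec:var}
We write $\|\cdot\|$ for $L^2$-norms and operator norms, and put
$\sigma=\sqrt K$. Let $\PW$ be the space of Fourier transforms
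$V(s)=\int_Iv(x)e^{-2\pi isx}dx$ of functions $v\in L^2(I;\C)$. The orthogonal
projection $\Pi$ onto $\PW$ is the convolution with $\sinc s=\sin(\pi s)/(\pi s)$.
For $V\in\PW$,
\begin{equation}\label{eq:PW}
\|V\|_\infty\le\|V\|,\qquad\|V'\|\le\pi\|V\|,\qquad
\|V^2\|=\|v*v\|\le\sigma\|V\|^2.
\end{equation}

\begin{proposition}\label{prop:var}
We have $2/3\le K\le1$. There is an even, positive, continuous function $f$ on
$I$, with $\|f\|=1$ and Fourier transform $F$, such that the following holds.
\begin{enumerate}
\item[(a)] The unit vectors $V\in\PW$ with $\|V^2\|=\sigma$ are exactly the
functions $e^{i\alpha}F(\cdot-t)$, $\alpha,t\in\R$. If $V_j\in\PW$ are unit
vectors with $\|V_j^2\|\to\sigma$, then their distance to this set tends to $0$.
\item[(b)] The function $f$ is monotone on $[0,\frac12]$, and
$|F(s)|\le C/(1+|s|)$.
\item[(c)] The operator $A=\Pi F^2\Pi$ on $\PW$ has an orthonormal basis of real
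eigenfunctions $\Psi_k$ with eigenvalues $\mu_k>0$, where
$$
\Psi_0=F,\quad\mu_0=K,\qquad\Psi_1=\frac{F'}{\|F'\|},\quad\mu_1=\frac K3,
\qquad\sum_{k\ge2}\mu_k\le\frac19.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The choice $v=\one_I$ gives $K\ge2/3$. The first inequality in~\eqref{eq:PW}
gives $K\le1$.

\emph{Compactness.} Let $V_j$ be a maximizing sequence. Since
$\|V_j^2\|\le\|V_j\|_\infty$, we can translate $V_j$ so that $|V_j(0)|\ge1/2$.
A subsequence converges weakly, hence pointwise, to some $V\ne0$. Put
$m=\|V\|^2$. The Brezis--Lieb lemma~\cite[Theorem~1.9]{LL} gives
$$
K=\|V\|_4^4+\lim\|V_j-V\|_4^4\le K(m^2+(1-m)^2).
$$
So $m=1$, the convergence is strong, and $V$ is a maximizer.

\emph{Structure of maximizers.} Every maximizer satisfies the Euler--Lagrange
equation $\Pi(|V|^2V)=KV$. Thus $v$ agrees on $I$ with a convolution of two
$L^2$-functions and is continuous there. Since $|v*v|\le|v|*|v|$, the function
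$f=|v|$ is a maximizer too. Its equation reads
$$
Kf(x)=\int_Ir(x-y)f(y)dy,\quad x\in I,\qquad r(x)=\int f(x+y)f(y)dy.
$$
The function $r$ is even, non-negative and continuous, and $r(0)=1$. Hence the
zero set of $f$ is both open and closed in $I$, so it is empty. It follows that
$r>0$ on $(-1,1)$. By the Perron--Frobenius theorem, $K$ is a simple eigenvalue
of the kernel $r(x-y)$. As $f(-\,\cdot)$ is also an eigenfunction, $f$ is even and
$r=f*f$.

Write $v=fe^{i\phi}$ with $\phi$ continuous. The equality $|v*v|=f*f$ means that
$e^{i\phi(x)+i\phi(y)}$ depends only on $x+y$. By continuity,
$\phi(x)+\phi(y)=2\phi(\frac{x+y}2)$, so $\phi$ is affine. Therefore
$V=e^{i\alpha}F(\cdot-t)$.

The operator $A$ is the Fourier conjugate of the operator on $L^2(I)$ with kernel
$r(x-y)$. We have $\langle V,AV\rangle=\int F^2|V|^2>0$ for $0\ne V\in\PW$, since
$F$ and $V$ are entire. By Mercer's theorem, $\tr A=1$, and the trace of $A$ on
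even functions is
\begin{equation}\label{eq:even}
\frac12\int_I(r(0)+r(2x))dx=\frac12+\frac14\Big(\int_If\Big)^2.
\end{equation}

\emph{Uniqueness.} Suppose that $f\ne\tilde f$ are two positive maximizers, and
let $c=\langle f,\tilde f\rangle\in(0,1)$. Write
$\tilde F=cF+\sqrt{1-c^2}\,G$, where $G$ is an even unit vector orthogonal to $F$.
Then
$$
\int F^2\tilde F^2=Kc^2+\mu(1-c^2),\qquad\mu:=\langle G,AG\rangle>0.
$$
This identity shows that $\mu$ is unchanged when $f$ and $\tilde f$ are
interchanged. The trace~\eqref{eq:even} is at least $K+\mu$. Consequently, both
$(\int f)^2$ and $(\int\tilde f)^2$ are at least $4K+4\mu-2\ge\frac23+4\mu$.
Splitting $f$ and $\tilde f$ into their means and mean-zero parts, we get
$$
c\ge2\left(\tfrac23+4\mu\right)-1=\tfrac13+8\mu,
\qquad\text{so that}\qquad K(3c-1)\ge16\mu.
$$
On the other hand, $\int F^3\tilde F=\int F\tilde F^3=Kc$ by the Euler--Lagrange
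equations. Hence
$$
0\le\int(F-\tilde F)^4=2(1-c)\big(K(1-3c)+3\mu(1+c)\big),
$$
which gives $K(3c-1)\le6\mu$. This contradiction proves (a).

By Riesz's inequality~\cite[Theorem~3.7]{LL}, the symmetric decreasing
rearrangement of $f$ is a maximizer, and so it equals $f$. Integration by parts
now gives (b). Finally, differentiating $\Pi(F^3)=KF$ yields $3AF'=KF'$. The
remaining eigenvalues add up to $1-4K/3\le1/9$, which proves (c).
\end{proof}

The remaining sections are arranged as follows. Section~\ref{sec:band} introduces
a random operator of finite range and describes it on the event that it has a
large eigenvalue. Section~\ref{sec:tail} computes the probability of this event.
The theorems are proved for Gaussian entries in Section~\ref{sec:gauss} and for
general entries in Section~\ref{sec:general}.

The letters $c$ and $C$ stand for positive constants that may vary. We use a
small parameter $\eta\in(0,1/100)$. The letter $\omega$ denotes a positive
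quantity that depends only on $\eta$, tends to $0$ as $\eta\downarrow0$, and may
vary from one occurrence to the next. Statements involving $\eta$ are made for
sufficiently small $\eta$ and $n\ge n_0(\eta)$. We write $\NN(S,x)$ for the number
of eigenvalues of $S$ above $x$.

\section{Band operators driven by white noise}\label{sec:band}
We treat the two ensembles together. Let $\FF=\R$ and $d=1$ in the Toeplitz case,
and $\FF=\C$ and $d=2$ in the Hankel case. Regard $L^2(\R;\FF)$ as a real Hilbert
space with $\langle\varphi,\psi\rangle=\operatorname{Re}\int\varphi\bar\psi$. For
an $\FF$-valued function $h$, let $[h]$ be the symmetric operator
$\psi\mapsto h\bar\psi$. Its quadratic form is $\langle\psi^2,h\rangle$.

A symmetric $\FF$-valued kernel $S(s,s')$ acts by
$\psi\mapsto\int S(\cdot,s')\overline{\psi(s')}ds'$. We denote the $L^2$-norm of
the kernel by $\|S\|_{HS}$. If $d=1$, then $\|S\|_{HS}^2$ is the sum of the squares
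of all eigenvalues. If $d=2$, the substitution $\psi\mapsto i\psi$ shows that the
spectrum is symmetric, and $\|S\|_{HS}^2$ is the sum of the squares of the positive
eigenvalues.

The extremal windows are parametrized by $z=t\in\R$ if $d=1$, and by
$z=(t,\alpha)\in\R\times(\R/\pi\Z)$ if $d=2$. With $\alpha=0$ for $d=1$, put
$$
F_z=e^{i\alpha}F(\cdot-t),\qquad A_z=\Pi[F_z^2]\Pi.
$$
The vector $F_z$ is defined up to sign, which will not matter. The eigenvalues of
$A_z$ are $\mu_k$, with eigenvectors $e^{i\alpha}\Psi_k(\cdot-t)$, and, if $d=2$,
also $-\mu_k$, with eigenvectors $ie^{i\alpha}\Psi_k(\cdot-t)$. The operator
vanishes on the orthogonal complement of these vectors. In particular,
$A_z\le K/3$ on $F_z^\perp$.

Define $u=u(n)\sim\sqrt{2\log n}$ and two further scales by
\begin{equation}\label{eq:scales}
u^{d-1}e^{-u^2/2}=1/n,\qquad\delta=u^{-8},\qquad L=u^{12}.
\end{equation}
Let $m=\lceil u^2\rceil$. Define the taper $g=g_n$ as the convolution of the
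indicator of $(1-\delta)I$ with $m$ uniform densities on $(\delta/m)I$. Then
$0\le g\le1$, $g=1$ on $(1-2\delta)I$, and $g(x)=0$ for $|x|\ge\frac12$. Its
Fourier transform is
$$
\beta(s)=(1-\delta)\sinc((1-\delta)s)\,\sinc^m(\delta s/m).
$$
For $|s|\ge L$ we have $|\beta(s)|\le u^{-2m}(L/|s|)^m$. Hence, with
$\beta_L=\beta\one_{[-L,L]}$ and $n$ large,
\begin{equation}\label{eq:beta}
|\beta(s)-\beta_L(s)|\le\frac{n^{-10}}{1+s^2},\qquad\|\beta_L\|\le1,\qquad
\|\beta_L-\sinc\|^2\le C\delta.
\end{equation}
The convolution with $\beta_L$ is denoted by $B$. Note that $\|B\|\le2$.

Let $W$ be an $\FF$-valued white noise on $\R$ whose $d$ real components are
independent and standard. Consider the kernel
\begin{equation}\label{eq:S}
S(s,s')=\int\beta_L(s-r)\beta_L(s'-r)W(dr),
\end{equation}
so that formally $S=B[W]B$. It vanishes for $|s-s'|>2L$. For an interval $J$, put
$S_J=\one_JS\one_J$. This operator depends only on the noise in the
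$L$-neighborhood of $J$, and $\E\|S_J\|_{HS}^2\le d|J|$. By the min-max principle,
$\lambda_1(S_J)$ increases with $J$. We call $z$ \emph{deep in $J$} if
$[t-2L,t+2L]\subset J$.

We will use the following standard bound for a centered Gaussian vector $G$ in a
Hilbert space:
\begin{equation}\label{eq:gtail}
\P[\|G\|>x]\le\sqrt2\exp\big(-x^2/(4\E\|G\|^2)\big).
\end{equation}

\begin{lemma}\label{lem:norm}
If $|J|\le2L^3$, then $\E\|S_J\|\le C\sqrt{\log u}$.
\end{lemma}

\begin{proof}
Restrict the noise to a union of at most $3L^3$ unit intervals $[a,a+1]$ which
covers the $L$-neighborhood of $J$. This does not change $S_J$. Now replace
$\beta_L$ by $\beta$. By~\eqref{eq:beta}, the mean $HS$-norm of the error is
$o(1)$. The convolution with $\beta$ is a contraction with values in $\PW$, so it
remains to bound the integrals of $V^2$ against the restricted noise, for
$V\in\PW$ with $\|V\|\le1$.

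Put $G_a=\sup_{0\le x\le1}|W([a,a+x])|$. After integration by parts, the
contribution of $[a,a+1]$ is at most $CG_a\int_a^{a+1}(|V|^2+|V'|^2)$.
By~\eqref{eq:PW}, the sum over $a$ is at most $C\max_aG_a$. The variables $G_a$
have uniformly Gaussian tails, so $\E\max_aG_a\le C\sqrt{\log L}$.
\end{proof}

The next lemma says that a large eigenvalue can only be produced by one extremal
window.

\begin{lemma}\label{lem:rough}
Let $|J|\le2L^3$. There is an event $\Omega_J$ with
$\P[\Omega_J^c]\le n^{-1-2\eta}$ on which the following holds.
\begin{enumerate}
\item[(a)] At most one eigenvalue of $S_J$ exceeds $0.8u$. If $d=1$, at most one
exceeds $0.8u$ in absolute value.
\item[(b)] If $\|\psi\|=1$ and $\langle\psi,S_J\psi\rangle\ge(1-\eta)\sigma u$,
then for some $z$ and some choice of sign,
$$
\|\psi\mp F_z\|\le\omega,\qquad
\|S_J-(u/\sigma)\one_JA_z\one_J\|\le\omega u.
$$
If $z$ is deep in $J$, the factors $\one_J$ can be omitted.
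\end{enumerate}
\end{lemma}

\begin{proof}
Borell's inequality~\cite{Borell} states the following. If a closed set has
probability at least $1/2$ under a centered Gaussian measure, then its sum with
the Cameron--Martin ball of radius $x$ has probability at least $1-e^{-x^2/2}$.

The Cameron--Martin unit ball of the kernel $S_J$ consists of the operators
$\one_JB[h]B\one_J$ with $\|h\|\le1$. By Lemma~\ref{lem:norm},
$\P[\|S_J\|\le\eta u]\ge1/2$. Hence, outside an event of probability at most
$e^{-(1+\eta)^2u^2/2}\le n^{-1-2\eta}$, there is $h$ with $\|h\|\le(1+\eta)u$ and
$\|S_J-\one_JB[h]B\one_J\|\le\eta u$. Directly from the kernels,
$$
\|\Pi[h]\|_{HS}=\|h\|,\qquad
\|(B-\Pi)[h]\|_{HS}=\|\beta_L-\sinc\|\,\|h\|=o(u).
$$
Therefore,
\begin{equation}\label{eq:h}
\|S_J-\one_J\Pi[h]\Pi\one_J\|\le2\eta u,\qquad
\|\one_J\Pi[h]\Pi\one_J\|_{HS}\le\|h\|\le(1+\eta)u.
\end{equation}
Since $(1+\eta)/\sqrt2+2\eta<0.8$, part (a) follows from Weyl's inequalities.

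In the situation of (b), put $V=\Pi\one_J\psi$. By~\eqref{eq:h}
and~\eqref{eq:PW},
$$
(1-C\eta)\sigma u\le\langle V^2,h\rangle\le(1+\eta)u\|V^2\|
\le(1+\eta)\sigma u\|V\|^2\le(1+\eta)\sigma u.
$$
It follows that $\|V\|\ge1-C\eta$, $\|V^2\|\ge\sigma-C\eta$ and
$\|h/u-V^2/\sigma\|^2\le C\eta$. As $V$ is obtained from $\psi$ by two orthogonal
projections, $\|V-\psi\|^2\le C\eta$. Proposition~\ref{prop:var}(a) provides $z$
with $\|V\mp F_z\|\le\omega$; if $V$ is real, the phase can be taken to be $0$ or
$\pi$. Then $\|V^2-F_z^2\|\le2\omega$, so that
$\|h-(u/\sigma)F_z^2\|\le\omega u$. Together with~\eqref{eq:h}, this gives the
second bound. Finally, $\|\one_{J^c}A_z\|_{HS}\to0$ uniformly over deep $z$,
because $A_z$ is a translate of a fixed Hilbert--Schmidt kernel, up to a phase.
\end{proof}

\section{The high excursion probability}\label{sec:tail}
Given $J$, define
$$
Y(z)=\frac1\sigma\langle F_z,S_JF_z\rangle,\qquad
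q(z)=\langle\zeta_z,(K-A_z)^{-1}\zeta_z\rangle,
$$
where $\zeta_z=S_JF_z-\sigma Y(z)F_z$ and the inverse is taken on $F_z^\perp$. The
field $Y$ is the noise scanned with the extremal windows. The field $q$ will
account for the gain from varying the shape of the window.

Put $\rho(z)=K^{-1}\langle F_z^2,F_0^2\rangle=
K^{-1}\cos(2\alpha)\int F^2F^2(\cdot-t)$. This function is smooth, equals $1$ only
at $z=0$, and vanishes at infinity. Its Hessian at $0$ is $-\Sigma$, where
$\Sigma=\kappa^2$ if $d=1$ and $\Sigma=\operatorname{diag}(\kappa^2,4)$ if $d=2$.
By Proposition~\ref{prop:var}(c),
$$
\kappa^2=\frac4K\langle F',AF'\rangle=\frac43\|F'\|^2=\frac{16\pi^2}3w^2.
$$
The volume of a clump will be close to $\upsilon=(2\eta/u)^d/\det\Sigma$.

\begin{lemma}\label{lem:clump}
Suppose that $\|S_J-(u/\sigma)A_{z_0}\|\le\omega u$. Then there is a ball $U$
with center $z_0$ and radius at most $\omega$ such that:
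\begin{enumerate}
\item[(a)] $Y>u/2$ on $U$, and $Y\le(1-\eta)u$ outside $U$;
\item[(b)] the volume of $\{z\in U:|\nabla Y(z)|_\infty\le\eta\}$ lies between
$(1-\omega)\upsilon$ and $(1+\omega)\upsilon$;
\item[(c)] for every $z\in U$,
$$
Y(z)+(1-\omega)\frac{q(z)}u\le\frac{\lambda_1(S_J)}\sigma
\le Y(z)+(1+\omega)\frac{q(z)}u.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Denote the quantity $\omega$ of the hypothesis by $\omega_0$. We may assume that
$\omega_0\ge\eta$. The derivatives of $z\mapsto F_z$ are bounded in $L^2$, so
$Y/u$ and $\rho(\cdot-z_0)$ differ by at most $C\omega_0$ in $C^2$-norm. Let $U$
have radius $\omega_0^{1/3}$. Since $1-\rho(z)\ge c\min(|z|^2,1)$, we have
$Y/u\le1-c\omega_0^{2/3}$ outside $U$ and on its boundary, whereas
$Y(z_0)/u\ge1-C\omega_0$. On $U$, we have $Y/u\ge1-C\omega_0^{2/3}$. This gives
(a).

On $U$, the Hessian of $Y$ is $-u(\Sigma+O(\omega_0^{1/3}))$. If
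$|y|_\infty\le\eta$, the strictly concave function $Y(z)-y\cdot(z-z_0)$ is smaller
on $\partial U$ than at $z_0$. Thus $\nabla Y=y$ at exactly one point of $U$. The
change of variables $y=\nabla Y(z)$ proves (b).

For $z\in U$ we have $\|S_J-(u/\sigma)A_z\|\le\omega u$. In particular,
$\lambda=\lambda_1(S_J)$ satisfies $|\lambda-\sigma u|\le\omega u$. Let $S^\perp$
be the compression of $S_J$ to $F_z^\perp$. On this space $K-A_z\ge2K/3$, so
$\lambda-S^\perp$ lies between the two operators $(1\pm\omega)(u/\sigma)(K-A_z)$.
Eliminating the component in $F_z^\perp$ from the eigenvalue equation gives
$$
\lambda=\sigma Y(z)+\langle\zeta_z,(\lambda-S^\perp)^{-1}\zeta_z\rangle,
$$
and (c) follows.
\end{proof}

Next we describe the field at a single point. Let $Z_k,Z_k'$, $k\ge0$, be
independent standard Gaussian variables. Put $Z=Z_1$ if $d=1$ and $Z=(Z_1,Z_0')$
if $d=2$, and let
$$
Q=\sum_{k\ge2}\frac{\mu_kZ_k^2}{K-\mu_k}
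+(d-1)\sum_{k\ge1}\frac{\mu_k(Z_k')^2}{K+\mu_k}.
$$
By Proposition~\ref{prop:var}, the coefficients are summable and at most $1/4$.
Hence $\E e^{\gamma Q}$ is finite and continuous in $\gamma<2$, and
\begin{equation}\label{eq:EQ}
\E e^Q=\prod_{k\ge2}\sqrt{\frac{K-\mu_k}{K-3\mu_k}}\quad(d=1),\qquad
\E e^Q=\sqrt2\prod_{k\ge2}\sqrt{\frac{K+\mu_k}{K-3\mu_k}}\quad(d=2).
\end{equation}
Fix a sequence $\tau_n\to\tau\in\R$ and define the events
$$
D_{\gamma,\nu}(z)=\{|\nabla Y(z)|_\infty\le\eta,\ Y(z)>\nu u,\
Y(z)+\gamma q(z)/u>u+\tau_n/u\}.
$$

\begin{lemma}\label{lem:point}
Fix $\gamma\in[\frac12,\frac32]$ and $\nu\in[\frac12,1)$. Uniformly in $J$ and in
$z$ deep in $J$,
$$
\P[D_{\gamma,\nu}(z)]\sim\frac{e^{-u^2/2-\tau}}{u\sqrt{2\pi}}\,
\E e^{\gamma Q}\;\E\big[e^{\gamma|Z|^2/2};\,|\Sigma^{1/2}Z|_\infty\le\eta\big].
$$
\end{lemma}

\begin{proof}
With $\varphi=B\one_J\bar F_z$, we have
$S_JF_z=\int\one_J\beta_L(\cdot-r)\varphi(r)W(dr)$. We compare this vector with
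$\zeta=\int\sinc(\cdot-r)\overline{F_z(r)}W(dr)$. By It\^o's isometry,
$$
\E\|S_JF_z-\zeta\|^2\le C\|\varphi-\bar F_z\|^2
+C\int|F_z(r)|^2\,\|\one_J\beta_L(\cdot-r)-\sinc(\cdot-r)\|^2dr.
$$
Proposition~\ref{prop:var}(b) gives $\int_{|r-t|>L}|F_z|^2\le C/L\le C\delta$.
Also, $\|(B-\Pi)\bar F_z\|\le\|f\|_\infty\|\beta_L-\sinc\|$ by Plancherel's
theorem. So the first term is at most $C\delta$. For $|r-t|\le L$, the factor
$\one_J$ in the second term can be dropped, and~\eqref{eq:beta} shows that this
term is at most $C\delta$ as well. By~\eqref{eq:gtail},
\begin{equation}\label{eq:close}
\|S_JF_z-\zeta\|\le u^{-2}
\end{equation}
outside an event of probability $O(e^{-cu^4})$, which is negligible.

The vector $\zeta$ lies in $\PW$, and
$\int F^2\Psi_j\Psi_k=\mu_k\one_{j=k}$. Hence the coordinates of $\zeta$ in the
eigenbasis of $A_z$ can be written as $\sqrt{\mu_k}Z_k$ and, if $d=2$,
$\sqrt{\mu_k}Z_k'$. The components of
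$\nabla Y(z)=2\sigma^{-1}\langle\nabla F_z,S_JF_z\rangle$ and $Y(z)$ itself are
bounded linear functionals of $S_JF_z$, and $\sqrt{q(z)}$ is a bounded seminorm of
this vector. Put $\bar q=|Z|^2/2+Q$. Since
$\mu_1/(K-\mu_1)=\mu_0/(K+\mu_0)=1/2$, the bound~\eqref{eq:close} gives
$$
Y(z)=Z_0+O(u^{-2}),\quad\nabla Y(z)=\Sigma^{1/2}Z+O(u^{-2}),\quad
\sqrt{q(z)}=\sqrt{\bar q}+O(u^{-2}),
$$
after a suitable choice of the signs of the $Z_k$ and $Z_k'$. In particular,
$|q(z)-\bar q|\le\bar q/u+O(u^{-3})$.

Thus, on the event~\eqref{eq:close}, $D_{\gamma,\nu}(z)$ contains and is contained
in events of the form
$$
\{|\Sigma^{1/2}Z|_\infty\le\eta+o(1),\ Z_0>y\},\qquad
y=\max\left(\nu u+o(1),\ u+\frac{\tau+o(1)-(\gamma+o(1))\bar q}u\right),
$$
where the terms $o(1)$ are deterministic. Condition on all variables except
$Z_0$. Then $u\sqrt{2\pi}e^{u^2/2}\P[Z_0>y]$ converges to $e^{\gamma\bar q-\tau}$.
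It is at most $(u/y)e^{u(u-y)}\le Ce^{7\bar q/4}$, which is integrable on
$\{|\Sigma^{1/2}Z|_\infty\le1\}$. Dominated convergence finishes the proof.
\end{proof}

We can now compute the high excursion intensity. Put
\begin{equation}\label{eq:cd}
c_d=\frac{\pi^{d-1}\sqrt{\det\Sigma}}{(2\pi)^{(d+1)/2}}\,\E e^Q.
\end{equation}
By~\eqref{eq:EQ}, $c_1=2\theta_T$ and $c_2=\sqrt2\,\theta_H$.

\begin{proposition}\label{prop:tail}
If $|J|\sim L^3$ and $\tau_n\to\tau$, then
$$
\P\big[\lambda_1(S_J)>\sigma(u+\tau_n/u)\big]\sim c_de^{-\tau}|J|/n.
$$
\end{proposition}

\begin{proof}
Call the event in question $E$. For the upper bound, let $J'$ be the
$4L$-neighborhood of $J$, and define $Y$ and $q$ by means of $S_{J'}$. On
$E\cap\Omega_{J'}$, apply Lemma~\ref{lem:rough}(b), with $J'$ in place of $J$, to
a top eigenvector $\psi$ of $S_J$. Since $\psi$ is supported in $J$, the resulting
point $z_0$ has its first coordinate within bounded distance of $J$. So all points
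within distance $1$ of $z_0$ are deep in $J'$, and Lemma~\ref{lem:clump} applies.
As $\lambda_1(S_{J'})\ge\lambda_1(S_J)$, it shows that $D_{1+\omega,1/2}(z)$
occurs for a set of deep $z$ of volume at least $(1-\omega)\upsilon$. By Fubini's
theorem,
\begin{equation}\label{eq:up}
\P[E]\le n^{-1-2\eta}+\frac1{(1-\omega)\upsilon}
\int_{z\text{ deep in }J'}\P[D_{1+\omega,1/2}(z)]\,dz.
\end{equation}

For the lower bound, define $Y$ and $q$ by means of $S_J$. Suppose that $\Omega_J$
occurs and that $Y(z_0)>(1-\eta)u$ for some deep $z_0$. Apply
Lemma~\ref{lem:rough}(b) to $\psi=F_{z_0}$. Since
$\|A_z-A_{z_0}\|\le2\|F_z\mp F_{z_0}\|$, the hypothesis of Lemma~\ref{lem:clump}
holds at $z_0$. Consequently, on $\Omega_J$ the set of deep $z$ for which
$D_{1-\omega,1-\eta}(z)$ occurs has volume at most $(1+\omega)\upsilon$, and it is
empty unless $E$ occurs. Hence
\begin{equation}\label{eq:low}
\int_{z\text{ deep in }J}\P[D_{1-\omega,1-\eta}(z)]\,dz
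\le(1+\omega)\upsilon\,\P[E]+\pi|J|n^{-1-2\eta}.
\end{equation}

Both domains of integration have volume asymptotic to $\pi^{d-1}|J|$. Insert
Lemma~\ref{lem:point} into~\eqref{eq:up} and~\eqref{eq:low}, use
$u^{d-1}e^{-u^2/2}=1/n$, and let $n\to\infty$. It remains to let
$\eta\downarrow0$ and to observe that
$$
(2\eta)^{-d}\,\E\big[e^{(1\pm\omega)|Z|^2/2};\,|\Sigma^{1/2}Z|_\infty\le\eta\big]
\to(2\pi)^{-d/2}(\det\Sigma)^{-1/2}.\qedhere
$$
\end{proof}

\section{Proofs in the Gaussian case}\label{sec:gauss}
\subsection{Proof of Theorems~\ref{th:T} and~\ref{th:H}}
Let $W$ be an $\FF$-valued white noise on $[0,n/2]$. Extend it to the circle
$\TT=\R/n\Z$ by the rule $W(-ds)=\overline{W(ds)}$, and put
$$
\xi_m=\frac1{\sqrt{dn}}\int_\TT e^{-2\pi ims/n}W(ds),\qquad m\in\Z.
$$
These variables are real and centered Gaussian. If $d=2$, they are i.i.d.\ with
variance $1$. If $d=1$, then $\xi_{-m}=\xi_m$, the variables with $m\ge0$ are
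independent, and all have variance $1$ except that $\E\xi_0^2=2$. The value of
$\xi_0$ is irrelevant, since it shifts the spectrum of $T_n$ by an amount which is
$o(b_n)$ in probability. Note that the law of $(\xi_m)$ does not depend on $n$.

Let $X$ be the infinite matrix $(\xi_{j-k})_{j,k\in\Z}$ if $d=1$, and
$(\xi_{j+k})_{j,k\in\Z}$ if $d=2$. Denote by $X_N$ its restriction to the indices
in $(-N/2,N/2]$. This is the matrix we wish to study. We first consider the
tapered matrix
$$
\tilde X_n=\big(g_n(j/n)\,X_{jk}\,g_n(k/n)\big)_{j,k\in\Z}.
$$

\emph{Passing to the band operator.} Identify a real vector $v\in\ell^2(\Z)$ with
the function $\psi(s)=n^{-1/2}\sum_kv_ke^{2\pi iks/n}$. This is an isometry onto
the real Hilbert space of functions $\psi\in L^2(\TT;\C)$ with
$\psi(-s)=\overline{\psi(s)}$. For finitely supported $v$,
$$
\sqrt{d/n}\,\langle v,Xv\rangle=\int_\TT|\psi|^2dW\quad(d=1),\qquad
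\sqrt{d/n}\,\langle v,Xv\rangle=\int_\TT\bar\psi^2dW\quad(d=2).
$$
Multiplication of $v_k$ by $g(k/n)$ corresponds to convolution of $\psi$ with the
periodization of $\beta$. Let $S$ be the operator on the above Hilbert space with
kernel~\eqref{eq:S}, the integral now being over $\TT$. If $d=1$, the real kernel
acts separately on the real and imaginary parts of $\psi$. By~\eqref{eq:beta} and
It\^o's isometry,
\begin{equation}\label{eq: approx}
\E\big\|\sqrt{d/n}\,\tilde X_n-S\big\|^2\le n^{-2}.
\end{equation}

\emph{Cutting the circle into blocks.} Let $p=\lfloor n/(2L^3)\rfloor$ and
$\ell=n/(2p)$. Put
$$
J_i^\pm=\big[(i-\tfrac12)\ell\mp L^2,\ (i+\tfrac12)\ell\pm L^2\big],
\qquad0\le i\le p.
$$
For $1\le i\le p-1$, the $L$-neighborhood of $J_i^+$ lies in $(0,n/2)$. The
compression of $S$ to functions supported in $J_i^\pm\cup(-J_i^\pm)$ is then
equivalent, through $\psi\mapsto\sqrt2\,\psi\one_{J_i^\pm}$, to the sum of $2/d$
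copies of the operator $S_{J_i^\pm}$ of Section~\ref{sec:band}. The operators
$S_{J_i^-}$, $1\le i\le p-1$, are independent.

For $i=0$ and $i=p$, the noise on the block is reflected. The proof of
Lemma~\ref{lem:norm} applies unchanged, with $|V|^2$ in place of $V^2$ if $d=1$.
So the compressions to $J_0^+$ and $J_p^+$ have norm $o(u)$ in probability.

Choose even functions $\chi_0,\dots,\chi_p$ on $\TT$ with $\sum_i\chi_i^2=1$, such
that $\chi_i$ is supported in $J_i^+\cup(-J_i^+)$ and has Lipschitz constant at
most $C/L^2$. We use the IMS localization formula; see~\cite[Section~3.1]{CFKS}.
The operator $R=S-\sum_i\chi_iS\chi_i$ has the kernel
$$
R(s,s')=\tfrac12S(s,s')\sum_i(\chi_i(s)-\chi_i(s'))^2.
$$
Since $S$ has range $2L$, we get $|R(s,s')|\le CL^{-2}|S(s,s')|$. Divide $\TT$
into arcs of length between $2L$ and $4L$. Then $S$ and $R$ are cyclically block
tridiagonal. By~\eqref{eq:gtail}, with probability tending to $1$ all blocks of
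$S$ have $HS$-norm at most $Cu\sqrt L$. Therefore
\begin{equation}\label{eq:IMS}
\P[\|R\|\le u^{-2}]\to1.
\end{equation}

\emph{Counting eigenvalues.} Put $x(\tau)=\sigma(u+(\tau+\log(c_d/2))/u)$.
By~\eqref{eq:abT}, \eqref{eq:abH}, \eqref{eq:scales} and the values of $c_d$,
$$
a_n+b_n\tau=\sqrt{n/d}\;x(\tau+o(1)).
$$
Let $N^\pm(\tau)$ be the number of $i\in\{1,\dots,p-1\}$ with
$\lambda_1(S_{J_i^\pm})>x(\tau)$. By Proposition~\ref{prop:tail},
\begin{equation}\label{eq:block}
\P[\lambda_1(S_{J_i^\pm})>x(\tau)]\sim e^{-\tau}/p.
\end{equation}

Fix $\varepsilon>0$ and let $\tau_n\to\tau$. We claim that, with probability
tending to $1$,
\begin{equation}\label{eq:sand}
\frac2dN^-(\tau+\varepsilon)\le\NN(\tilde X_n,a_n+b_n\tau_n)
\le\frac2dN^+(\tau-\varepsilon).
\end{equation}
By~\eqref{eq: approx}, we may replace $\tilde X_n$ by $\sqrt{n/d}\,S$. For the
lower bound, compress $S$ to the union of the sets $\pm J_i^-$, $1\le i\le p-1$.
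These sets are more than $2L$ apart, so the compression is a direct sum. For the
upper bound, note that $\psi\mapsto(\chi_i\psi)_i$ is an isometry. Hence
$\sum_i\chi_iS\chi_i$ is a compression of the direct sum of the block operators
belonging to $J_0^+,\dots,J_p^+$. The blocks $i=0,p$ contribute no eigenvalues at
our level. With probability tending to $1$, all events $\Omega_{J_i^+}$,
$1\le i\le p-1$, occur. Since $\sigma>0.8$, each $S_{J_i^+}$ then has at most one
eigenvalue above $x(\tau-\varepsilon)$. Together with~\eqref{eq:IMS}, this
proves~\eqref{eq:sand}.

Both $N^-(\tau)$ and $N^+(\tau)$ lie between $N^-(\tau+\varepsilon)$ and
$N^+(\tau-\varepsilon)$. By~\eqref{eq:block}, the expected difference of the last
two numbers tends to $e^{-\tau}(e^\varepsilon-e^{-\varepsilon})$. Letting
$\varepsilon\downarrow0$, we conclude that
\begin{equation}\label{eq:count}
\P\Big[\NN(\tilde X_n,a_n+b_n\tau_n)=\tfrac2dN^-(\tau)=\tfrac2dN^+(\tau)\Big]\to1.
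\end{equation}
The same is true with $-W$ in place of $W$.

The blocks $J_i^-$ are independent. By~\eqref{eq:block} and the Poisson limit
theorem, the process $N^-(\tau)$ converges in finite-dimensional distributions to
$\#\{k:\Gamma_k>\tau\}$. If $d=1$, Lemma~\ref{lem:rough}(a) shows that a given
block is counted for both $W$ and $-W$ with probability $o(1/p)$. So the two
counting processes converge jointly to independent limits. If $d=2$, the spectrum
of each $S_J$ is symmetric, and the two counting processes are equal.

\emph{Removing the taper.} Given $N$, let $n$ be the least integer with
$(1-2\delta(n))n\ge N$. Then $X_N$ is a principal submatrix of $\tilde X_n$, while
$\tilde X_N$ is obtained by multiplying $X_N$ on both sides by a diagonal
contraction. By the min-max principle,
\begin{equation}\label{eq:taper}
\NN(\pm\tilde X_N,x)\le\NN(\pm X_N,x)\le\NN(\pm\tilde X_n,x),\qquad x>0.
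\end{equation}
Since $n/N=1+O(u^{-8})$, we have $a_N+b_N\tau=a_n+b_n(\tau+o(1))$. At this level
the two outer terms of~\eqref{eq:taper} converge to the same law. They are ordered
and integer-valued, so all three terms agree with probability tending to $1$.
Joint convergence of the counts at finitely many levels is equivalent to joint
convergence of the ordered eigenvalues. This proves Theorems~\ref{th:T}
and~\ref{th:H} for Gaussian entries.

\subsection{Proof of Theorem~\ref{th:vec}}
Let $d=1$, and let $N$ and $n$ be related as above. Put
$\Lambda_i=\lambda_1(S_{J_i^+})$ for $1\le i\le p-1$, let $i_*$ be an index
maximizing $\Lambda_i$, and write $J=J_{i_*}^+$. Apply~\eqref{eq:count}
and~\eqref{eq:taper} on a fine finite grid of levels. We find that
$\lambda_1(X_N)/\sqrt n$ and $\lambda_2(X_N)/\sqrt n$ both equal
$\Lambda_{i_*}+o(1/u)$ in probability, and that
$$
u\Big(\Lambda_{i_*}-\max_{i\ne i_*}\Lambda_i\Big)\to\sigma(\Gamma_1-\Gamma_2)>0
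\quad\text{in distribution.}
$$
Let $v$ be one of the top two eigenvectors of $X_N$, and let $\psi$ be the
corresponding function on $\TT$. The taper equals $1$ on the support of $v$. Hence,
by~\eqref{eq: approx} and~\eqref{eq:IMS},
$$
\sum_i\langle\chi_i\psi,S\chi_i\psi\rangle\ge\Lambda_{i_*}-o(1/u)
\quad\text{in probability.}
$$
In view of the gap just found, $\|\chi_{i_*}\psi\|\to1$ in probability. Moreover,
$\varphi=\sqrt2\,\one_J\chi_{i_*}\psi$ satisfies
$\langle\varphi,S_J\varphi\rangle/u\to\sigma$.

With probability tending to $1$, Lemma~\ref{lem:rough}(b) applies to the top
eigenvector of $S_J$. It gives $t$ such that $\|\one_{J^c}F_t\|\le\omega$ and
$\|S_J-(u/\sigma)\one_JA_t\one_J\|\le\omega u$. Since $A_t\le K/3$ on
$F_t^\perp$, the function $\varphi$ is within $\omega$ of a unimodular multiple of
$F_t$.

The Riemann sums $n^{-1}\sum_{|k|<n/2}f(k/n)e^{2\pi iks/n}$, restricted to
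$|s|\le n/2$, converge to $F$ locally uniformly, and their $L^2$-norms tend to
$1$. So they converge in $L^2$. Taking Fourier coefficients, we see that $v$ is
within $\omega$ of a vector with entries
$$
\sqrt{2/n}\,f(k/n)\cos(\vartheta k+\phi),\qquad\vartheta=2\pi t/n.
$$
The frequency $\vartheta$ is the same for both eigenvectors. As $f$ is uniformly
continuous, $N/n\to1$ and $\eta$ is arbitrary, the theorem follows. For later use,
note that $t$ is within bounded distance of $J$. Hence
$\min(\vartheta,\pi-\vartheta)\ge2(\log N)/N$ with probability tending to $1$.

\section{Proofs in the general case}\label{sec:general}
Put $l=\sqrt{\log n}$. All three theorems will be transferred by the following
comparison.

\begin{lemma}\label{lem:lind}
Fix $r\ge1$. For $1\le i\le r$, let
$$
M^{(i)}(y)=M_0^{(i)}+n^{-1/2}\sum_{m=1}^{2n}y_mM_m^{(i)},
$$
where the $M_m^{(i)}$ are deterministic real symmetric matrices of order at most
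$n^C$, and $\|M_m^{(i)}\|\le C$ for $m\ge1$. Let $e_n^{(i)}$ be real numbers.
Suppose that the vector $\big(l(\lambda_1(M^{(i)}(y))-e_n^{(i)})\big)_{i\le r}$
converges in distribution when the $y_m$ are independent standard Gaussian
variables. Then it has the same limit when $y_m=\xi_m$.
\end{lemma}

\begin{proof}
Let $\varepsilon_n$ be the supremum of $l^4\E[y_m^2;|y_m|>n^{1/4}]$ over all $m$
and over both sequences. By~\eqref{eq:moment}, $\varepsilon_n\to0$. Put
$$
b=l^3\min(l,\varepsilon_n^{-1/2}),\qquad
\Phi_i(y)=b^{-1}\log\tr e^{bM^{(i)}(y)}.
$$
Then $0\le\Phi_i-\lambda_1(M^{(i)})\le Cl^2/b=o(1/l)$, so we may replace
$\lambda_1(M^{(i)})$ by $\Phi_i$.

Duhamel's formula and H\"older's inequality for traces give
$$
|\partial_m^j\tr e^{bM^{(i)}}|\le(Cb/\sqrt n)^j\tr e^{bM^{(i)}},\qquad j\le3.
$$
Hence $|\partial_m^j\Phi_i|\le Cb^{j-1}n^{-j/2}$ for $1\le j\le3$. Let $G(y)$ be a
smooth compactly supported test function evaluated at
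$(l(\Phi_i(y)-e_n^{(i)}))_{i\le r}$. Since $b\ge l$,
$$
|\partial_m^2G|\le Clb/n,\qquad|\partial_m^3G|\le Clb^2/n^{3/2}.
$$
Replace the Gaussian variables by the $\xi_m$ one at a time, expanding $G$ to
second order. The first two moments agree. Bound the remainder by the second
derivative when $|y_m|>n^{1/4}$, and by the third derivative otherwise. The total
change of $\E G$ is at most
$$
Clb\,\varepsilon_nl^{-4}+Clb^2n^{-1/4}\le C\varepsilon_n^{1/2}+Cl^9n^{-1/4}\to0.
\qedhere
$$
\end{proof}

\subsection{Proof of Theorems~\ref{th:T} and~\ref{th:H}}
For a symmetric $n\times n$ matrix $M$, let $M^{[k]}$ be the operator on the
$k$-th exterior power of $\R^n$ given by
$$
M^{[k]}(x_1\wedge\dots\wedge x_k)=\sum_jx_1\wedge\dots\wedge Mx_j\wedge\dots\wedge x_k.
$$
It is linear in $M$, has order at most $n^k$ and norm at most $k\|M\|$, and
$$
\lambda_1(M^{[k]})=\lambda_1(M)+\dots+\lambda_k(M).
$$
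As before, we may take $\xi_0=0$. Each $\xi_m$ enters $T_n$ or $H_n$ with a
coefficient matrix of norm at most $2$. Apply Lemma~\ref{lem:lind} to finitely
many of the matrices $(\pm n^{-1/2}T_n)^{[k]}$, or $(\pm n^{-1/2}H_n)^{[k]}$, with
centerings $ka_n/\sqrt n$. Since $lb_n/\sqrt n$ is a positive constant, the partial
sums of the normalized extreme eigenvalues have the same joint limit as in the
Gaussian case. Taking differences proves both theorems.

\subsection{Proof of Theorem~\ref{th:vec}}
Let $\Theta$ be the set of multiples of $n^{-2}$ in
$[(\log n)/n,\pi-(\log n)/n]$. Let $P_\vartheta$ be the orthogonal projection onto
the span of the two vectors with entries
$$
\sqrt{2/n}\,f(j/n-\tfrac12)\cos\vartheta j,\qquad
\sqrt{2/n}\,f(j/n-\tfrac12)\sin\vartheta j.
$$
By Proposition~\ref{prop:var}(b) and summation by parts, these vectors are
asymptotically orthonormal, uniformly in $\vartheta\in\Theta$. Put
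$M=T_n/\sqrt n$, and let $P$ be the projection onto the span of $v_1$ and $v_2$.
It suffices to show that $\max_{\vartheta\in\Theta}\tr(PP_\vartheta)\to2$ in
probability. For Gaussian entries this was proved in Section~\ref{sec:gauss}.

Consider
$$
\Delta_n=l\Big(\max_{\vartheta\in\Theta}\lambda_1\big((M+P_\vartheta/l)^{[2]}\big)
-\lambda_1(M^{[2]})\Big).
$$
We have $\max_\vartheta\tr(PP_\vartheta)\le\Delta_n\le2$, so $\Delta_n\to2$ in
probability for Gaussian entries. The maximum over $\vartheta$ is the largest
eigenvalue of a direct sum of at most $4n^2$ matrices. Therefore
Lemma~\ref{lem:lind} applies, and $\Delta_n\to2$ in probability in general.

Let $\vartheta$ attain the maximum, and let $P'$ be the projection onto the span
of two top eigenvectors of $M+P_\vartheta/l$. Then
$$
\Delta_n=\tr(P'P_\vartheta)-l\big(\lambda_1(M)+\lambda_2(M)-\tr(P'M)\big),
$$
while
$$
\lambda_1(M)+\lambda_2(M)-\tr(P'M)\ge(\lambda_2(M)-\lambda_3(M))(2-\tr(P'P)).
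$$
By Theorem~\ref{th:T}, $l(\lambda_2(M)-\lambda_3(M))$ converges in distribution to
a positive random variable. It follows that $\tr(P'P_\vartheta)\to2$ and
$\tr(P'P)\to2$ in probability. Hence $\|P-P_\vartheta\|\to0$ in probability, which
proves the theorem.

\end{document}
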